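\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}

\title{Seiberg--Witten Invariants from the Cochains of a Four-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define Seiberg--Witten equations on the simplicial cochains of a triangulated Riemannian four-manifold. They form a finite system with an exact lattice gauge symmetry, built from the combinatorial Hodge star operator and an analogous operator on spinors. We prove that they have the same Seiberg--Witten and Bauer--Furuta invariants as the smooth equations, once the mesh is smaller than an inverse power of the volume. It follows that the Seiberg--Witten invariants can be computed from a triangulation by an algorithm, and that on a manifold of bounded geometry they are at most the exponential of a power of the volume.
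\end{abstract}

\maketitle

\section{Introduction}

In \cite{Wi}, Wilson defined a combinatorial Hodge star operator on the cochains of a triangulated Riemannian manifold. He showed that on a surface it recovers the period matrix in the limit of fine triangulations. In dimension four, the Hodge star enters the equations of gauge theory, which distinguish smooth structures. We show here that the Seiberg--Witten invariants can also be recovered from cochains, exactly and at a finite mesh.

The unknowns of our \emph{combinatorial monopole equations} are a $1$-cochain and one positive spinor at each vertex. The main result, stated precisely as Theorem~\ref{thm:main}, is the following.

\begin{thm} \label{thm:A}
Let $X$ be a closed oriented Riemannian $4$-manifold with a spin$^c$ structure. On every regular triangulation of small enough mesh, the combinatorial monopole equations have a compact space of admissible solutions modulo gauge, and they represent the Bauer--Furuta invariant of $X$. If $b^+\geq 2$, counting their solutions gives the Seiberg--Witten invariant. The mesh required is an inverse polynomial in the volume and in bounds for the local geometry.
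\end{thm}

The bound on the mesh involves no spectral gap and no transversality of the smooth moduli space. This gives two consequences whose statements do not mention the discretization.

\begin{thm} \label{thm:B}
There is an algorithm which, given a combinatorial triangulation of a closed oriented $4$-manifold with $b^+\geq 2$ and a homology orientation, lists all of its non-zero Seiberg--Witten invariants. For manifolds with $b_1=0$, there is also an algorithm which produces a polynomial map with rational coefficients representing the Bauer--Furuta invariant of any spin$^c$ structure.
\end{thm}

\begin{thm} \label{thm:C}
There is an absolute constant $C$ with the following property. If $X$ has $b^+\geq 2$, sectional curvature in $[-1,1]$, injectivity radius at least $1$ and volume $V$, then for every spin$^c$ structure $\fs$,
\[
|\SW(X,\fs)|\leq \exp\big((2+V)^C\big).
\]
There are such manifolds, homeomorphic to a K3 surface and of arbitrarily large volume, for which $\max_{\fs}|\SW(X,\fs)|\geq \exp(V/C)$.
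\end{thm}

Section~\ref{sec:smooth} reviews the smooth theory and proves the two estimates we need from it. In section~\ref{sec:whitney} we use the combinatorial star operator to discretize the self-duality equation.

The Dirac equation is harder to discretize, for two reasons. First, placing both kinds of spinors at the vertices gives a square matrix, of index zero, whatever the true index may be. Second, one cannot simply fix the Coulomb gauge, since the first eigenvalue on coexact $1$-forms can be exponentially small in the volume \cite{Ru}. In section~\ref{sec:spinors} we extend the Whitney embedding to spinors in a gauge covariant way, which removes the second difficulty. In section~\ref{sec:chiral} we remove the first with a combinatorial chirality operator, defined in the same manner as the combinatorial star.

Theorem~\ref{thm:A} is proved in section~\ref{sec:monopole}. In the last two sections we write the invariant as a finite dimensional integral, deduce Theorems~\ref{thm:B} and~\ref{thm:C}, and compute a family of examples.

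\section{Background and Attributions}

The approximation of forms by cochains is due to Whitney \cite{Wh}, Dodziuk \cite{Do}, and Dodziuk and Patodi \cite{DP}. The combinatorial star operator we use is that of \cite{Wi}. Our interpolation arguments follow the usual pattern of finite element theory, see \cite{AFW}.

The Seiberg--Witten invariants were introduced in \cite{Wit}; see \cite{Mo} for an account. Furuta \cite{Fu} approximated the monopole map in finite dimensions using eigenspaces of the smooth operators, and Bauer and Furuta \cite{BF} obtained from this their stable cohomotopy invariant. We use their topological framework without change.

The closest earlier result to Theorem~\ref{thm:B} is that of Manolescu, Ozsv\'ath and Thurston \cite{MOT}. They gave a combinatorial description, modulo $2$, of the Ozsv\'ath--Szab\'o invariants, which were introduced as conjectural counterparts of the Seiberg--Witten invariants. H\"ohn \cite{Ho} has recently announced a state sum which detects an exotic smooth structure. We know of no earlier algorithm for the integer Seiberg--Witten invariants or for the Bauer--Furuta invariants, and of no earlier upper bound of the kind in Theorem~\ref{thm:C}.

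Several ideas below come from lattice gauge theory. The obstruction to naive chiral fermions was found by Nielsen and Ninomiya \cite{NN}. The relation \eqref{eq:GW} is a form of the Ginsparg--Wilson relation \cite{GW}. Defining a chiral Dirac operator by a spectral projection is the idea of Neuberger's overlap operator \cite{Ne}, and restricting to gauge fields of small curvature is L\"uscher's admissibility condition \cite{Lu}. For the linear theory, lattice index theorems have been proved on tori and on integral affine manifolds by Adams \cite{Ad}, Yamashita \cite{Ya}, Kubota \cite{Ku}, and Aoki, Fukaya, Furuta, Matsuo, Onogi and Yamaguchi \cite{AF}. Gauge invariant finite elements built from parallel transport were studied by Christiansen and Halvorsen \cite{CH}.

What is new here is the nonlinear system on a triangulated curved manifold, the identification of its invariant, and the polynomial bound on the mesh.

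\section{Smooth Setting} \label{sec:smooth}

Let $X$ be a closed connected oriented Riemannian $4$-manifold. We scale the metric so that the injectivity radius is at least $2$, and so that the curvature tensor and its first three covariant derivatives are bounded by $1$.

Fix a spin$^c$ structure $\fs$, with spinor bundle $S=S^+\oplus S^-$ and Clifford multiplication $\rho$. Let $\gamma$ be the operator equal to $\pm1$ on $S^\pm$. Fix a smooth spin$^c$ connection $\nabla$, and let $iF_0$ be half the curvature it induces on $\det S^+$. For a real $1$-form $a$, put $\nabla_a=\nabla+ia$ and $F_a=F_0+da$, and let $D_a$ be the Dirac operator of $\nabla_a$. It is formally self-adjoint and anticommutes with $\gamma$. On $S^+$ it satisfies
\begin{equation} \label{eq:weitz}
D_a^2=\nabla_a^*\nabla_a+\tfrac14\mathrm{scal}+i\rho(F_a^+).
\end{equation}
For $\psi\in S^+$, define a self-dual form $q(\psi)$ by $\langle q(\psi),\beta\rangle=\langle i\rho(\beta)\psi,\psi\rangle$. Then $|q(\psi)|^2=2|\psi|^4$. Fix also a smooth self-dual form $\omega$.

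\begin{defn}
The monopole map is
\[
\mu(a,\psi)=\big(F_a^+-q(\psi)-\omega,\ D_a\psi\big).
\]
\end{defn}

It is equivariant under the gauge transformations $u:X\to U(1)$, which act by $(a,\psi)\mapsto(a-iu^{-1}du,\,u^{-1}\psi)$.

We use the following conventions throughout. The letter $C$ denotes absolute constants. We fix a number $N\geq2$ which bounds $\vol X$, $\|F_0\|_{C^1}$ and $\|\omega\|_{C^1}$, and a number $\Lambda\geq N$. We write
\[
A\lesssim B \quad\text{for}\quad A\leq\Lambda^CB,
\qquad\text{and we put}\qquad p=8/3 .
\]
The $L^r$ norm is $\|\ \|_r$, and $\|\Psi\|_{1,r}=\|\Psi\|_r+\|\nabla_a\Psi\|_r$. We use the Sobolev embeddings $L^{8/5}_1\subset L^{p}$, $L^2_1\subset L^4$ and $L^p_1\subset L^8$. By Kato's inequality they hold for the covariant norms, with absolute constants.

We also use the Poincar\'e lemma in the following form \cite{IL}. On a bounded convex domain, a closed $L^r$ form, $1<r<\infty$, has a primitive whose $L^r_1$ norm is at most a constant times the $L^r$ norm of the form.

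\begin{lemma} \label{lemma:ell}
Let $a\in L^8$ satisfy $\|da\|_p\leq\Lambda$. For $\Psi\in L^2(S)$,
\begin{align}
\|\Psi\|_{1,2}&\lesssim\|\Psi\|_2+\|D_a\Psi\|_2, \label{eq:e1}\\
\|\Psi\|_{1,p}+\|\Psi\|_8&\lesssim\|\Psi\|_2+\|D_a\Psi\|_p, \label{eq:e2}\\
\|\nabla_a\nabla_a\Psi\|_2&\lesssim\|\Psi\|_2+\|D_a\Psi\|_{1,2}. \label{eq:e3}
\end{align}
In particular $D_a$ is self-adjoint with domain $L^2_1$.
\end{lemma}

\begin{proof}
On a unit ball, the Poincar\'e lemma gives a form $b$ with $db=F_a$ whose $L^p_1$ and $L^8$ norms are $\lesssim1$. After a gauge transformation, $D_a=D+i\rho(b)$, where $D$ is the Dirac operator of the spin structure of the ball. We apply the interior estimates for $D$, on shrinking balls, to the equation
\[
D\Psi=D_a\Psi-i\rho(b)\Psi .
\]
Multiplication by $b$ maps $L^2$ to $L^{8/5}$, maps $L^p$ to $L^2$, and maps $L^4$ to $L^p$. So we bound $\Psi$ successively in $L^{8/5}_1\subset L^p$, in $L^2_1\subset L^4$, and in $L^p_1\subset L^8$. The first two steps use $\|D_a\Psi\|_2$ and the third uses $\|D_a\Psi\|_p$.

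The product of two elements of $L^p_1$ lies in $L^2_1$. Hence, when $\|D_a\Psi\|_{1,2}$ is finite, the right side of the equation is bounded in $L^2_1$, and $\Psi$ is bounded in $L^2_2$. The terms of $\nabla_a\nabla_a\Psi$ which involve $b$ are bounded in $L^2$ for the same reason. Summing over a cover by at most $CN$ balls proves the three inequalities.
\end{proof}

The next lemma is the usual a priori bound, in a form which allows errors. Its conclusion does not involve $\Lambda$.

\begin{lemma} \label{lemma:apriori}
There is an absolute constant $C_1$ with the following property. If $a\in L^8$, $da\in L^p$, $\psi\in L^p_1(S^+)$ and
\[
\|\mu(a,\psi)\|_p\leq N^{-C_1}\big(1+\|\psi\|_2^2\big),
\]
then $\|\psi\|_2+\|da\|_p\leq N^{C_1}$.
\end{lemma}

\begin{proof}
Put $e=F_a^+-q(\psi)$ and $w=|\psi|^{2p-4}$. We pair \eqref{eq:weitz}, applied to $\psi$, with $w\psi$. This is allowed because $w\psi\in L^{8/5}_1$. Pointwise,
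\[
\operatorname{Re}\langle\nabla_a\psi,\nabla_a(w\psi)\rangle\geq w|\nabla_a\psi|^2,
\qquad
|\langle D_a\psi,D_a(w\psi)\rangle|\leq w|\nabla_a\psi|^2+Cw|D_a\psi|^2 .
\]
Since $\langle F_a^+,q(\psi)\rangle=2|\psi|^4+\langle e,q(\psi)\rangle$, we obtain
\[
\int|\psi|^{2p}\leq C\int|\psi|^{2p-4}|D_a\psi|^2+C\int(1+|e|)\,|\psi|^{2p-2}.
\]
Let $y=\|\psi\|_{2p}^2$. H\"older's inequality gives $y^2\leq C\|D_a\psi\|_p^2+C(N+\|e\|_p)y$, and so
\[
y\leq C\big(N^2+\|\mu(a,\psi)\|_p\big).
\]
Now $\|\psi\|_2^2\leq Ny$. For $C_1$ large, the hypothesis therefore gives $y\leq CN^2$, and then $\|d^+a\|_p\leq CN^2$.

By Stokes' theorem, $\|da\|_2^2=2\|d^+a\|_2^2$. The form $da$ is closed and $d^*da=2d^*d^+a$. The interior $L^p$ estimates for $d+d^*$ then give
\[
\|da\|_p\leq C\big(\|d^+a\|_p+\|da\|_2\big)\leq CN^3. \qedhere
\]
\end{proof}

We now recall the invariants. Let $\Pic=H^1(X;\mathbb{R})/H^1(X;2\pi\mathbb{Z})$. Take the pairs $(a,\psi)$ of class $L^p_1$ with $d^*a=0$, and divide by the remaining gauge transformations which equal $1$ at a base point. The result is a bundle of Banach spaces over $\Pic$, whose projection records the harmonic part $a_0$ of $a$. The values of $\mu$ lie in a second such bundle, with fiber $L^p(\wedge^+)\oplus L^p(S^-)$. The group $U(1)$ acts on both bundles. We have $\mu=\ell+c$, where $\ell=(d^+,D_{a_0})$ is a family of linear Fredholm operators. The map $c$ sends bounded sets to precompact sets, since $L^p_1\subset L^{2p}$ is compact.

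Let $f=\ell+c$ be any equivariant map of this form, defined on an invariant open set, whose zero set is compact. Near the zero set, approximate $c$ by a map into a subbundle $\cW$ of finite rank which is transverse to $\ell$. Restrict to $\ell^{-1}\cW$ and apply the Pontryagin--Thom collapse. This gives a class $[f]$ in the $U(1)$-equivariant stable cohomotopy of the Thom spectrum of the index of $\ell$ over $\Pic$, see \cite[\S2]{BF}. It depends only on $f$ near its zero set, and it has two standard properties:
\begin{enumerate}
\item[(H)] The class is unchanged by a homotopy of such maps with compact zero set.
\item[(R)] If $c$ takes values in a closed subbundle $\cW$ transverse to $\ell$, of any rank, then $f$ has the same class as its restriction $\ell^{-1}\cW\to\cW$.
\end{enumerate}

\begin{defn}
The Bauer--Furuta invariant is $\BF(X,\fs)=[\mu]$.
\end{defn}

In \cite{BF} the completions are $L^2_k$ with $k$ large, but the class is the same. Indeed, one may approximate $c$ by composing it with smooth spectral cutoffs of a Laplacian, which are uniformly bounded on every Sobolev space with exponent in $(1,\infty)$. By elliptic bootstrapping, zeros of the resulting maps which are bounded in $L^p_1$ are bounded in $L^2_k$. So one finite dimensional map represents both classes.

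Suppose now that no zero of $f$ has $\psi=0$. Then the finite dimensional map descends to a section of a vector bundle over the quotient by $U(1)$. After a small generic perturbation, its zero set is a closed manifold of dimension
\[
d=\tfrac14\big(c_1(\fs)^2-2\chi(X)-3\sigma(X)\big),
\]
which is oriented by a homology orientation of $X$. The \emph{count} of $f$ is the integral over this manifold of $u^{d/2}$, where $u$ is the Euler class of the circle bundle. It is taken to be zero unless $d$ is even and non-negative. The count satisfies (R), and it satisfies (H) for homotopies having no zeros with $\psi=0$.

We say that $\omega$ is \emph{off the wall} if the harmonic part of $F_0^+-\omega$ has $L^2$ norm at least $1$. In that case no zero of $\mu$ has $\psi=0$. If also $b^+\geq2$, the count of $\mu$ is the Seiberg--Witten invariant $\SW(X,\fs)$.

\section{Whitney Forms} \label{sec:whitney}

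Let $\Delta$ be the regular Euclidean $4$-simplex with unit edges.

\begin{defn}
A smooth triangulation $K$ of $X$ is $N$-regular of mesh $\eta$ if, for each $4$-simplex, the barycentric parametrization $\phi:\eta\Delta\to X$ satisfies
\[
|d\phi|,\ |d\phi^{-1}|,\ |\nabla d\phi|\leq N .
\]
\end{defn}

The standard (edgewise) subdivisions of a fixed smooth triangulation produce finitely many shapes. So they are $N$-regular for a single $N$, with $\eta\to0$. From now on $K$ is $N$-regular, the base point is a vertex, and
\begin{equation} \label{eq:standing}
\Lambda\geq N^{C_0},\qquad \eta\leq\Lambda^{-C_0}.
\end{equation}
Here $C_0>C_1+1$ is an absolute constant. It is taken so large that each of the finitely many quantities below which is $\lesssim\eta^{1/4}$ is as small as we require. By comparing volumes, the number of simplices at each vertex is $\lesssim1$.

Let $C^j$ be the real $j$-cochains of $K$, and let $\lambda_v$ be the barycentric coordinate of a vertex $v$. Let $W$ be the Whitney embedding of cochains into forms, and let $R$ be the de Rham map, given by integration. Recall that $dW=W\delta$ and $RW=\mathrm{Id}$, and that both maps induce isomorphisms on cohomology \cite{Wh}, \cite{Do}. If $z$ is a cocycle, then $Wz$ has constant coefficients in the barycentric coordinates of each simplex. It follows that
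\begin{equation} \label{eq:inv}
\|Wz\|_r\lesssim\eta^{4/r-2}\|Wz\|_2\qquad(2\leq r\leq\infty).
\end{equation}

We give cochains the inner product $\langle x,y\rangle=\langle Wx,Wy\rangle$. Following \cite{Wi}, the combinatorial star operator on $C^2$ is defined by
\[
\langle\bigstar x,y\rangle=\int_XWx\wedge Wy .
\]
The compression of $\bigstar$ to the harmonic $2$-cochains is symmetric, and it is invertible by Poincar\'e duality. Let $\cH^+_K$ be the sum of its positive eigenspaces. This space has dimension $b^+$, and the intersection form is positive definite on it.

\begin{defn}
Let $T=\delta C^1\oplus\cH^+_K$ and $T^+=\{(Wz)^+ : z\in T\}$. Let $\Pi$ be the $L^2$-orthogonal projection of self-dual forms onto $T^+$.
\end{defn}

The space $T^+$ will be the target of the discrete self-duality equation. The next theorem says that it has the right size and that it approximates all self-dual forms.

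\begin{thm} \label{thm:T}
The following hold:
\begin{enumerate}
\item $T^++\im d^+=L^p(\wedge^+)$, and $d^+a\in T^+$ if and only if $da\in W\delta C^1$.
\item For $\beta\in L^2_1(\wedge^+)$,
\[
\|\beta-\Pi\beta\|_2\lesssim\eta\,\|\beta\|_{1,2},
\qquad
\|\beta-\Pi\beta\|_p\lesssim\eta^{1/2}\|\beta\|_{1,2}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $Z$ be the space of closed $L^p$ $2$-forms whose cohomology class is represented in $\cH_K^+$. For $\zeta\in Z$,
\begin{equation} \label{eq:pos}
\|\zeta\|_2^2=2\|\zeta^+\|_2^2-\int\zeta\wedge\zeta\leq2\|\zeta^+\|_2^2 .
\end{equation}
So $\zeta\mapsto\zeta^+$ is injective on $Z$. The exact forms have codimension $b^+$ in $Z$, and $\im d^+$ has codimension $b^+$ in $L^p(\wedge^+)$. Hence this map is a bijection from $Z$ to $L^p(\wedge^+)$. Now $Z$ is the sum of $WT$ and the exact forms, and these two spaces intersect in $W\delta C^1$. This proves (1).

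For (2) we may assume that $\beta$ is smooth. Write $\beta=\zeta^+$ with $\zeta\in Z$. Then $d\zeta=0$ and $d^*\zeta=2d^*\beta$, so $\zeta$ is smooth. The Bochner formula and \eqref{eq:pos} give $\|\zeta\|_{1,2}\leq C\|\beta\|_{1,2}$.

On $\Delta$, a closed $2$-form has a primitive whose $L^4_1$ norm is controlled by the $L^4$ norm of the form. Elements of $L^4_1$ have traces on edges. By Stokes' theorem, $R$ is therefore bounded on closed $2$-forms in the $L^4$ norm, and hence in the $L^2_1$ norm. Also $WR$ fixes constant forms. Subtracting the mean on each simplex and scaling, we find that $z_0=R\zeta$ satisfies
\begin{equation} \label{eq:interp}
\|\zeta-Wz_0\|_r\lesssim\eta^{4/r-1}\|\beta\|_{1,2}\qquad(2\leq r\leq4).
\end{equation}
The cocycle $z_0$ has the same class as $\zeta$, so it lies in $T$. The case $r=2$ gives the first estimate.

Now write $\Pi\beta=(Wz)^+$ with $z\in T$. Then $(Wz-Wz_0)^+=\Pi(\zeta-Wz_0)^+$. So \eqref{eq:pos} and \eqref{eq:interp} give $\|Wz-Wz_0\|_2\lesssim\eta\|\beta\|_{1,2}$. By \eqref{eq:inv}, the $L^p$ norm of $Wz-Wz_0$ is $\lesssim\eta^{1/2}\|\beta\|_{1,2}$. Adding \eqref{eq:interp} for $r=p$ completes the proof.
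\end{proof}

\section{Whitney Spinors} \label{sec:spinors}

For $a\in C^1$ we write $\nabla_a$, $D_a$ and $F_a$ for the objects attached to the form $Wa$. We write $a_{vw}$ for the value of $a$ on the edge from $v$ to $w$, with $a_{vv}=0$.

\begin{defn}
A cochain $a\in C^1$ is admissible if $\|W\delta a\|_p<\Lambda$.
\end{defn}

Let $C^0(S)=\bigoplus_vS_v$, with the sum over the vertices, and define $C^0(S^\pm)$ similarly. For $x$ near $v$, let $\tau_v(x):S_v\to S_x$ be parallel transport for $\nabla$ along the short geodesic.

\begin{defn}
For $a\in C^1$ and $\xi\in C^0(S)$, the Whitney spinor $W_a\xi$ is
\[
W_a\xi\,(x)=\sum_v\lambda_v(x)\,\exp\Big(-i\sum_w\lambda_w(x)a_{vw}\Big)\,\tau_v(x)\xi_v .
\]
We denote the space of these spinors by $\cV_a=\cV_a^+\oplus\cV_a^-$.
\end{defn}

This is a Lipschitz section of $S$ with value $\xi_v$ at $v$.

The \emph{lattice gauge group} consists of the continuous maps $u:X\to U(1)$ which, on each simplex, are the exponential of an affine function. For such a map, $-iu^{-1}du=Wz$ with $z$ a cocycle. On the star of $v$ we have $u=u(v)\exp(i\sum_w\lambda_wz_{vw})$. It follows that
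\begin{equation} \label{eq:cov}
W_{a+z}(u^{-1}\xi)=u^{-1}W_a\xi .
\end{equation}
So the lattice gauge group acts on the pairs $(a,\xi)$, and $(a,\xi)\mapsto(Wa,W_a\xi)$ is equivariant.

For the rest of this section $a$ is admissible. Let $\Sigma_v$ be the closed star of $v$, and put $f_v=N+\sup_{\Sigma_v}|W\delta a|$. Since $W\delta a$ has constant coefficients on each simplex,
\begin{equation} \label{eq:fv}
\sum_v\eta^4f_v^{p}\lesssim1,\qquad\text{and hence}\qquad
f_v\lesssim\eta^{-3/2},\qquad\sum_v\eta^4f_v^8\lesssim\eta^{-8}.
\end{equation}

On $\Sigma_v$ we work in the \emph{radial gauge}. That is, we use normal coordinates at $v$, we trivialize $S$ by $\tau_v$, and we arrange by \eqref{eq:cov} that $a_{vw}=0$ for all $w$. Then $a_{ww'}=\delta a(v,w,w')$ on the remaining edges of $\Sigma_v$. So $\nabla_a$ differs from $d$ by a term of size $\lesssim\eta f_v$.

In this gauge, the coefficient of $\lambda_w\xi_w$ in $W_a\xi$ is a unitary matrix function which equals $1$ at $w$ and has derivative $\lesssim\eta f_v$. Let $\hat\xi=\sum_w\lambda_w\xi_w$ be the ordinary interpolant. On each simplex $\sigma$ of $\Sigma_v$ we conclude that
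\begin{equation} \label{eq:model}
\eta^{-1}|W_a\xi-\hat\xi|+|\nabla_aW_a\xi-d\hat\xi|\lesssim\eta f_v\max_{w\in\sigma}|\xi_w| .
\end{equation}

\begin{lemma} \label{lemma:inv}
Let $\Phi=W_a\xi$. On each $4$-simplex $\sigma$, and for $r=2,4$,
\begin{equation} \label{eq:locinv}
\sup_\sigma\big(|\Phi|+\eta|\nabla_a\Phi|\big)\lesssim\max_{w\in\sigma}|\xi_w|\lesssim\eta^{-4/r}\|\Phi\|_{L^r(\sigma)} .
\end{equation}
Moreover, $\|\Phi\|_\infty+\|\nabla_a\Phi\|_\infty\lesssim\eta^{-2}\|\Phi\|_{1,2}$.
\end{lemma}

\begin{proof}
The inequalities \eqref{eq:locinv} hold for $\hat\xi$ and $d\hat\xi$ by scaling. They pass to $\Phi$ by \eqref{eq:model}, since $\eta^2f_v\lesssim\eta^{1/2}$. The case $r=4$ gives $\max|\xi_w|\lesssim\eta^{-1}\|\Phi\|_{1,2}$.

The form $d\hat\xi$ has constant coefficients on $\sigma$. Using \eqref{eq:model} twice, we get
\[
\sup_\sigma|\nabla_a\Phi|\lesssim\eta^{-2}\|\nabla_a\Phi\|_{L^2(\sigma)}+\eta f_v\max|\xi_w| .
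\]
By \eqref{eq:fv}, the last term is $\lesssim\eta^{-3/2}\|\Phi\|_{1,2}$.
\end{proof}

We now show that Whitney spinors approximate all spinors, uniformly in the gauge field.

\begin{thm} \label{thm:app}
If $\Phi$ and $D_a\Phi$ lie in $L^2_1(S)$, then there is $\xi\in C^0(S)$ with
\[
\|\Phi-W_a\xi\|_{1,2}\lesssim\eta\,\big(\|\Phi\|_2+\|D_a\Phi\|_{1,2}\big).
\]
\end{thm}

\begin{proof}
Let $G=\nabla_a\Phi$. We first work on a single star $\Sigma_v$, in the radial gauge, and write $\|\ \|$ for the norm of $L^2(\Sigma_v)$. Put
\[
e_v=\|\nabla_aG\|+\|G\|+f_v\|\Phi\|+\eta f_v\|G\| .
\]
The star is a union of $\lesssim1$ regular simplices, connected through $3$-faces. So it satisfies the Poincar\'e inequality with constant $\lesssim\eta$.

Let $\bar G$ be the mean of $G$. Let $A$ be the affine function of the normal coordinates which has $dA=\bar G$ and the same mean as $\Phi$. The Poincar\'e inequality gives, in turn,
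\[
\|G-\bar G\|\lesssim\eta e_v,\qquad\|d\Phi-dA\|\lesssim\eta e_v,\qquad\|\Phi-A\|\lesssim\eta^2e_v .
\]
Let $\xi^v$ consist of the values of $A$ at the vertices of $\Sigma_v$, and let $\Phi_v=W_a\xi^v$. The bound on $\nabla d\phi$ gives $\eta^{-1}|\hat\xi^v-A|+|d\hat\xi^v-dA|\lesssim\eta|\bar G|$. Also $\eta^2\max_w|\xi^v_w|\lesssim\|\Phi\|+\eta\|G\|$. Together with \eqref{eq:model}, these estimates yield
\begin{equation} \label{eq:star}
\eta^{-1}\|\Phi-\Phi_v\|+\|\nabla_a(\Phi-\Phi_v)\|\lesssim\eta e_v .
\end{equation}
This inequality is gauge invariant, so we may now return to the original gauge.

Define $\xi_v=\Phi_v(v)$. On a $4$-simplex $\sigma$ containing $v$, the difference $W_a\xi-\Phi_v$ is the Whitney spinor with values $(\Phi_w-\Phi_v)(w)$ at the vertices $w$. By \eqref{eq:locinv} and \eqref{eq:star},
\[
|(\Phi_w-\Phi_v)(w)|\lesssim\eta^{-2}\|\Phi_w-\Phi_v\|_{L^2(\sigma)}\lesssim e_v+e_w .
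\]
By \eqref{eq:locinv} again, the covariant $L^2_1(\sigma)$ norm of $W_a\xi-\Phi_v$ is $\lesssim\eta\sum_{w\in\sigma}e_w$. Therefore
\[
\|\Phi-W_a\xi\|_{1,2}^2\lesssim\eta^2\sum_ve_v^2 .
\]
Since $1/p+1/8=1/2$, H\"older's inequality and \eqref{eq:fv} give
\[
\sum_ve_v^2\lesssim\|G\|_{1,2}^2+\|\Phi\|_8^2+\|G\|_p^2 .
\]
Lemma~\ref{lemma:ell} bounds the right side as required.
\end{proof}

\section{Combinatorial Chirality Operator} \label{sec:chiral}

The combinatorial star is the compression of the Hodge star to the Whitney forms. We treat $\gamma$ in the same way, except that we first replace each spinor by its graph under the Dirac operator.

Let $a$ be admissible, and put
\[
J_a=1-\gamma D_a .
\]
For $\psi$ in $S^+$ we have $J_a\psi=\psi+D_a\psi$. Since $\gamma D_a$ is skew-adjoint, $J_a:L^2_1(S)\to L^2(S)$ is an isomorphism, and $\|J_a\Psi\|_2^2=\|\Psi\|_2^2+\|D_a\Psi\|_2^2$. A direct computation gives
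\begin{equation} \label{eq:GW}
\gamma J_a+J_a\gamma=2\gamma .
\end{equation}

\begin{defn}
For $\xi,\xi'\in C^0(S)$, with $\Psi=W_a\xi$ and $\Psi'=W_a\xi'$, put
\begin{align*}
M_a(\xi,\xi')&=\langle J_a\Psi,J_a\Psi'\rangle=\langle\Psi,\Psi'\rangle+\langle D_a\Psi,D_a\Psi'\rangle,\\
H_a(\xi,\xi')&=\langle\gamma J_a\Psi,J_a\Psi'\rangle=\langle\gamma\Psi,\Psi'\rangle+\langle\gamma D_a\Psi,D_a\Psi'\rangle-2\langle D_a\Psi,\Psi'\rangle .
\end{align*}
The combinatorial chirality operator $\Gamma_a$ on $C^0(S)$ is defined by
\[
M_a(\Gamma_a\xi,\xi')=H_a(\xi,\xi').
\]
Let $E_a^+$ and $E_a^-$ be its positive and negative spectral subspaces. The combinatorial Dirac operator
\[
\cD_a:C^0(S^+)\to E_a^-
\]
is the restriction to $C^0(S^+)$ of the spectral projection onto $E_a^-$.
\end{defn}

The matrices of $M_a$ and $H_a$ are local, in that they couple only neighboring vertices. By \eqref{eq:cov}, all of these objects are equivariant under the lattice gauge group.

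The next theorem shows that $\cD_a$ is a finite dimensional reduction of a small perturbation of $D_a$.

\begin{thm} \label{thm:chiral}
Let $a$ be admissible. Every eigenvalue of $\Gamma_a$ is at distance $\lesssim\eta$ from $1$ or $-1$. There are a finite rank operator $Q_a:L^2_1(S^+)\to L^\infty(S^-)$ and an injective linear map $\iota_a:E_a^-\to L^\infty(S^-)$, both gauge equivariant and continuous in $a$, with the following properties. Put $\widetilde D_a=D_a-Q_a$ and $\cW_a=\iota_aE_a^-$.
\begin{enumerate}
\item $\|Q_a\psi\|_2\lesssim\eta\,\|J_a\psi\|_2$ and $\|Q_a\psi\|_p\lesssim\eta^{1/4}\|J_a\psi\|_2$.
\item The operator $\widetilde D_a:L^p_1(S^+)\to L^p(S^-)$ is transverse to $\cW_a$, and $\widetilde D_a^{-1}\cW_a=\cV_a^+$.
\item $\widetilde D_aW_a\xi=\iota_a\cD_a\xi$ for $\xi\in C^0(S^+)$, and $\|\iota_a\zeta\|_\infty\lesssim\eta^{-2}M_a(\zeta,\zeta)^{1/2}$.
\end{enumerate}
\end{thm}

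\begin{proof}
Write $J=J_a$, and let $P$ be the orthogonal projection of $L^2(S)$ onto $J\cV_a$. The map $JW_a$ is an isometry for $M_a$, and it carries $\Gamma_a$ to the restriction of $P\gamma P$ to $J\cV_a$.

Let $\Psi\in L^2_1$ and $\Phi=J^{-1}\Psi$. Then $\|\Phi\|_{1,2}\lesssim\|\Psi\|_2$ by \eqref{eq:e1}, and $D_a\Phi=\gamma(\Phi-\Psi)$. We apply Theorem~\ref{thm:app} to $\Phi$, and then apply $J$. This gives $\|(1-P)\Psi\|_2\lesssim\eta\|\Psi\|_{1,2}$. By \eqref{eq:e1}, there is therefore a number $\epsilon\lesssim\eta$ such that
\begin{equation} \label{eq:eps}
\|(1-P)\Psi\|_2\leq\epsilon\,\|J\Psi\|_2\qquad\text{for all }\Psi\in L^2_1 .
\end{equation}

Let $\hat\gamma=J\gamma J^{-1}$. This is a unitary involution of $L^2(S)$, whose $\pm1$ eigenspaces are $JL^2_1(S^\pm)$. It preserves $J\cV_a$, so it commutes with $P$. By \eqref{eq:GW} we have $\gamma+\hat\gamma=2\gamma J^{-1}$. Then \eqref{eq:eps} gives $\|(1-P)(\gamma+\hat\gamma)\|\leq2\epsilon$.

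Consider the self-adjoint operator
\[
\Gamma'=P\gamma P-(1-P)\hat\gamma .
\]
It satisfies
\[
\gamma-\Gamma'=(1-P)(\gamma+\hat\gamma)+P(\gamma+\hat\gamma)(1-P),
\]
so $\|\gamma-\Gamma'\|\leq4\epsilon$. Hence the spectrum of $\Gamma'$ lies within $4\epsilon$ of $\pm1$, and so does that of $\Gamma_a$.

Let $\pi^\pm$ and $\tilde\pi^\pm$ be the positive and negative spectral projections of $\gamma$ and of $\Gamma'$. Then $\|\pi^\pm-\tilde\pi^\pm\|\leq4\epsilon$. In particular $\pi^-$ maps $\im\tilde\pi^-$ isomorphically onto $L^2(S^-)$. From the definition of $\Gamma'$,
\begin{equation} \label{eq:split}
\im\tilde\pi^-=JW_aE_a^-\ \oplus\ (1-P)JL^2_1(S^+).
\end{equation}
Let $P^\pm$ be the orthogonal projection onto $JW_aE_a^\pm$, and define
\[
Q_a\psi=\pi^-P^+J\psi,\qquad\iota_a=\pi^-JW_a|_{E_a^-}.
\]
These depend continuously on $a$, because $\Gamma_a$ has a spectral gap at $0$. By \eqref{eq:split}, $\iota_a$ is injective.

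For $\psi\in L^2_1(S^+)$, the decomposition \eqref{eq:split} shows that $P^+J\psi=\tilde\pi^+J\psi$. Since $\|\pi^-\tilde\pi^+\|\leq4\epsilon$, we get the first estimate in (1). By Lemma~\ref{lemma:inv} and \eqref{eq:e1}, the $L^\infty$ norm of an element of $J\cV_a$ is $\lesssim\eta^{-2}$ times its $L^2$ norm. This gives the bound in (3). It also gives
\[
\|Q_a\psi\|_p\leq\|Q_a\psi\|_2^{3/4}\|Q_a\psi\|_\infty^{1/4}\lesssim\eta^{3/4-1/2}\|J\psi\|_2 ,
\]
which completes (1).

Since $D_a\psi=\pi^-J\psi$, we have
\[
\widetilde D_a\psi=\pi^-\big(P^-J\psi+(1-P)J\psi\big).
\]
The two terms in parentheses lie in the two summands of \eqref{eq:split}, and $\pi^-$ is an isomorphism from their sum to $L^2(S^-)$. So $\widetilde D_a\psi\in\cW_a$ exactly when $(1-P)J\psi=0$, that is, when $\psi\in\cV_a^+$. In that case we obtain the identity in (3).

The same formula shows that every $\varphi\in L^2(S^-)$ can be written as $\widetilde D_a\psi+w$ with $w\in\cW_a$. If $\varphi\in L^p$, then $D_a\psi\in L^p$, and so $\psi\in L^p_1$ by \eqref{eq:e2}. This proves (2).
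\end{proof}

\begin{cor}
For admissible $a$, the signature of the Hermitian form $H_a$ is twice the index of the Dirac operator. That is, it equals $\frac14(c_1(\fs)^2-\sigma(X))$.
\end{cor}

\begin{proof}
By part (2) of the theorem, the index is $\dim C^0(S^+)-\dim E_a^-$. Also $\dim E_a^++\dim E_a^-=2\dim C^0(S^+)$.
\end{proof}

\section{Combinatorial Monopole Equations} \label{sec:monopole}

\begin{defn}
For admissible $a\in C^1$ and for $\xi\in C^0(S^+)$, the combinatorial monopole map is
\[
\mu_K(a,\xi)=\Big(\Pi\big(F_a^+-q(W_a\xi)-\omega\big),\ \cD_a\xi\Big)\in T^+\oplus E_a^- .
\]
The combinatorial monopole equations are $\mu_K(a,\xi)=0$.
\end{defn}

Written out, these equations say that $\xi$ lies in the positive spectral subspace of $\Gamma_a$, and that
\[
\langle(1+\bigstar)\delta a,z\rangle=2\,\langle q(W_a\xi)+\omega-F_0^+,Wz\rangle\qquad\text{for all }z\in T .
\]

Let $B$ be the quotient of the set of admissible cochains by the lattice gauge transformations which equal $1$ at the base point. Sending $a$ to the harmonic part of $Wa$, together with $\delta a$, identifies $B$ with the product of $\Pic$ and a convex neighborhood of $0$ in $\delta C^1$. So the vector bundles $C^0(S^+)$ and $E^-$ over $B$ are pulled back from $\Pic$, by isomorphisms which are unique up to homotopy.

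Thus $\mu_K$ is a $U(1)$-equivariant map from an open subset of one finite rank bundle over $\Pic$ to another. If its zero set is compact, it has a class $[\mu_K]$ as in section~\ref{sec:smooth}. If in addition no zero has $\xi=0$, it has a count.

\begin{thm} \label{thm:main}
There is an absolute constant $C_0$ such that the following hold for every $N$-regular triangulation satisfying \eqref{eq:standing}.
\begin{enumerate}
\item The zero set of $\mu_K$ is compact modulo gauge. Every zero satisfies $\|W\delta a\|_p\leq\Lambda/2$ and $\|\mu(Wa,W_a\xi)\|_p\lesssim\eta^{1/4}$.
\item The virtual bundle $C^0(S^+)-E^-$ is the index bundle of the Dirac operator, and $[\mu_K]=\BF(X,\fs)$.
\item If $b^+\geq2$ and $\omega$ is off the wall, then no zero has $\xi=0$, and the count of $\mu_K$ is $\SW(X,\fs)$.
\end{enumerate}
\end{thm}

We will deform the two equations one at a time. Put $\beta=q(\psi)+\omega-F_0^+$, and for $s,t\in[0,1]$ define
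\[
\mu_{s,t}(a,\psi)=\big(d^+a-\beta+s(1-\Pi)\beta,\ \ D_a\psi-tQ_a\psi\big).
\]
Here $a\in L^8$ is a $1$-form with $\|da\|_p<\Lambda$, and $\psi\in L^p_1(S^+)$. If $t\neq0$, we require $a$ to be a Whitney form. Note that $\mu_{0,0}=\mu$.

\begin{lemma} \label{lemma:key}
If $\|\mu_{s,t}(a,\psi)\|_p\leq\eta$, then
\[
\|da\|_p\leq\Lambda/2,\qquad\|\psi\|_{1,p}\lesssim1,\qquad\|\mu(a,\psi)\|_p\lesssim\eta^{1/4}.
\]
If $\omega$ is off the wall, then also $\|q(\psi)\|_2\geq1/2$.
\end{lemma}

\begin{proof}
By the first estimate of Theorem~\ref{thm:chiral}(1), we have $\|D_a\psi\|_2\leq\frac12\|J_a\psi\|_2+N\eta$. Hence $\|J_a\psi\|_2\leq2\|\psi\|_2+1$. The second estimate then gives
\[
\|D_a\psi\|_p\lesssim\eta^{1/4}(1+\|\psi\|_2).
\]
So by \eqref{eq:e2},
\begin{equation} \label{eq:psi}
\|\psi\|_{1,p}+\|\psi\|_8\lesssim1+\|\psi\|_2 .
\end{equation}
Since $|\nabla q(\psi)|\leq C|\psi||\nabla_a\psi|$ and $1/8+1/p=1/2$, it follows that $\|\beta\|_{1,2}\lesssim1+\|\psi\|_2^2$. Theorem~\ref{thm:T} now gives
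\[
\|(1-\Pi)\beta\|_p\lesssim\eta^{1/2}(1+\|\psi\|_2^2).
\]
Altogether,
\[
\|\mu(a,\psi)\|_p\lesssim\eta^{1/4}(1+\|\psi\|_2^2).
\]
By \eqref{eq:standing}, Lemma~\ref{lemma:apriori} applies. It gives $\|\psi\|_2+\|da\|_p\leq N^{C_1}\leq\Lambda/2$. With \eqref{eq:psi}, this proves the three inequalities.

Finally, the harmonic part of $F_a^+-\omega$ does not depend on $a$. If $\omega$ is off the wall, it follows that $\|q(\psi)\|_2\geq1-\|\mu(a,\psi)\|_2\geq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:key}, the zero set of each homotopy below is bounded and stays away from $\|da\|_p=\Lambda$. A closed bounded set of zeros of a map of the form $\ell+c$ is compact. So (H) applies to each homotopy. If $\omega$ is off the wall, none of these zeros has $\psi=0$, and the count is preserved as well.

\emph{Step 1: the gauge field.}
By Lemma~\ref{lemma:apriori}, all zeros of $\mu$ satisfy $\|da\|_p<\Lambda$. The homotopy $\mu_{s,0}$ therefore shows that $[\mu]=[\mu_{1,0}]$.

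The first component of $\mu_{1,0}$ is $d^+a-\Pi\beta$. So the nonlinear part of $\mu_{1,0}$ takes values in $T^+\oplus L^p(S^-)$. By Theorem~\ref{thm:T}(1), this subbundle is transverse to $\ell$, and its preimage consists of the pairs with $da\in W\delta C^1$. By (R) we may restrict to these pairs.

If $da=dWb$, then $a-Wb$ is closed. So it equals $Wz+df$ for some cocycle $z$ and some $f\in L^8_1$. Thus $a$ is gauge equivalent to a Whitney form, by a transformation which acts continuously on $L^p_1$ and $L^p$. A gauge transformation relating two Whitney forms belongs to the lattice gauge group. So the restricted map is defined on a bundle over $B$ with fiber $L^p_1(S^+)$, and it takes values in $T^+\oplus L^p(S^-)$.

\emph{Step 2: the Dirac operator.}
On this bundle the homotopy $\mu_{1,t}$ is defined, since $Q_a$ is gauge equivariant. It has the form $\ell+c$, since $Q_a$ has finite rank. So $[\mu]$ is the class of
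\[
\mu_{1,1}(a,\psi)=\big(d^+a-\Pi\beta,\ \widetilde D_a\psi\big).
\]

\emph{Step 3: the spinor.}
By Theorem~\ref{thm:chiral}, $\widetilde D_a$ is transverse to $\cW_a$, and the preimage of $\cW_a$ is $\cV_a^+$. Under the isomorphisms $W_a$ and $\iota_a$, the restriction of $\mu_{1,1}$ to $\cV^+$ is $\mu_K$. So Lemma~\ref{lemma:key} proves (1). It remains to see that this restriction does not change the class. This is (R), except that $\cW_a$ varies over $B$ and not only over $\Pic$.

We work over a compact part of $B$ which contains the zeros in its interior. Choose a finite rank subbundle $\cW'$ of $L^p(S^-)$ over $\Pic$, transverse to $D_{a_0}$. Take it so large that the compact operators $\widetilde D_a-D_{a_0}$, and the inclusions of the spaces $\cW_a$, are uniformly approximated by maps into $\cW'$. Since transversality is an open condition, replacing them by these approximations deforms both $\mu_{1,1}$ and its restriction slightly, and changes neither class.

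After this replacement $\widetilde D_a^{-1}\cW'=D_{a_0}^{-1}\cW'$, and by (R) we may restrict to this bundle. It is the direct sum of $\widetilde D_a^{-1}\cW_a$ and a complement, which $\widetilde D_a$ maps isomorphically onto a complement of $\cW_a$ in $\cW'$. Scale to zero the dependence of the first component of the map on this complement. The zero set does not move. The resulting map is a fiberwise suspension of the restriction to $\widetilde D_a^{-1}\cW_a$. This proves (2) and (3).
\end{proof}

The solutions themselves also converge.

\begin{cor}
Fix $X$, $\fs$, $\nabla$, $\omega$, $N$ and $\Lambda$. Let $(a_n,\xi_n)$ solve the combinatorial monopole equations on $N$-regular triangulations with mesh tending to zero. After gauge transformations, a subsequence of $(Wa_n,W_{a_n}\xi_n)$ converges in $L^p_1$ to a solution of the Seiberg--Witten equations.
\end{cor}

\begin{proof}
By Lemma~\ref{lemma:key}, the sequence is bounded in Coulomb gauge, and its image under $\mu=\ell+c$ tends to zero. Since $c$ is compact and $\ell$ is Fredholm, a subsequence converges.
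\end{proof}

\begin{rmk}
As with the Whitney inner product in \cite{Wi}, the coefficients of the equations are integrals computed with the smooth metric. The proof compares them with the smooth equations. It does not give an independent, combinatorial proof of invariance.
\end{rmk}

\section{Applications to Four-Manifolds} \label{sec:app}

We first write the Seiberg--Witten invariant as an integral. Assume that $b^+\geq2$, that $\omega$ is off the wall, and that $d$ is even and non-negative. Let $n$ be the total number of simplices of $K$, so that $n\leq\eta^{-C}$.

By \eqref{eq:fv}, an admissible cochain has $|\delta a|<\pi$ on every triangle. So it is determined by its link variables $e^{ia_{vw}}$, up to a cocycle with values in $2\pi\mathbb{Z}$. Such a cocycle is a lattice gauge transformation which acts trivially on $\xi$. We fix the rest of the based gauge freedom by setting the link variables on a maximal tree equal to $1$. This identifies $B$ with an open subset of a torus of dimension at most $n$, and it trivializes the bundle $C^0(S)$ over $B$.

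Let
\[
Y=\{(a,\xi,\zeta)\ :\ a\in B,\ \ 0\neq\xi\in C^0(S^+),\ \ \zeta\in E_a^+\}.
\]
Adding $\zeta$ to the second component of $\mu_K$ gives an equivariant map from $Y$ to the fixed vector space $T^+\oplus C^0(S)$. It is a suspension of $\mu_K$, so it has the same count. Let $x_i$ be its real components in an orthonormal basis of $T^+$. Let $z_j$ be its complex components in orthonormal bases of the spaces $S_v$.

By \eqref{eq:inv} and Lemma~\ref{lemma:inv}, the norms we have used on these finite dimensional spaces are equivalent up to factors $\eta^{-C}$. Also $E_a^+$ and $E_a^-$ are orthogonal for $M_a$. So there is a number $\epsilon_0=\eta^{C}$ such that Lemma~\ref{lemma:key} applies on the set
\[
Y_0=\{|x_i|\leq\epsilon_0\text{ and }|z_j|\leq\epsilon_0\text{ for all }i,j\}.
\]
It follows that $Y_0$ is compact, and that on it $\eta^{C}\leq|\xi|\leq\eta^{-C}$ and $|\zeta|\leq1$.

Choose smooth functions $\chi_1$ and $\chi_2$ supported in $(-\epsilon_0,\epsilon_0)$, such that $\int\chi_1=1$ and $\chi_2=1$ near $0$. We obtain them by rescaling fixed bump functions. Let $\alpha=\operatorname{Im}\langle d\xi,\xi\rangle/|\xi|^2$, which is a connection form for the action of $U(1)$ on $Y$. Put
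\[
\Theta_j=-\frac1{2\pi}\,d\big(\chi_2(|z_j|)\,(d\arg z_j-\alpha)\big).
\]
Near $z_j=0$ this form equals $d\alpha/2\pi$, so it extends smoothly.

\begin{thm} \label{thm:integral}
With the orientation given by the homology orientation of $X$,
\[
\SW(X,\fs)=\int_{Y/U(1)}\Big(\frac{d\alpha}{2\pi}\Big)^{d/2}\wedge\bigwedge_i\chi_1(x_i)\,dx_i\wedge\bigwedge_j\Theta_j .
\]
\end{thm}

\begin{proof}
Each $z_j$ is a section of the line bundle associated with $Y\to Y/U(1)$, and $\Theta_j$ is the pullback by $z_j$ of a Thom form of that bundle. Its Euler class is represented by $d\alpha/2\pi$. So the product over $i$ and $j$ is a compactly supported form which is Poincar\'e dual to the zero set. The integral is therefore the count of $\mu_K$, and Theorem~\ref{thm:main} applies.
\end{proof}

We also need the standard bound on the spin$^c$ structures which can occur. Suppose that $\SW(X,\fs)\neq0$. Then the smooth equations have solutions for arbitrarily small $\omega$, and \eqref{eq:weitz} gives $\|F_a^+\|_2^2\leq C\vol X$ for such a solution. Since $d\geq0$, we have $c_1(\fs)^2\geq2\chi+3\sigma\geq-C\vol X$. Now $\|F_a\|_2^2=2\|F_a^+\|_2^2-\pi^2c_1(\fs)^2$. By elliptic estimates, the harmonic representative $h$ of $c_1(\fs)$ therefore satisfies
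\begin{equation} \label{eq:basic}
\|h\|_{C^1}\leq C\|h\|_2\leq C(\vol X)^{1/2}.
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:C}]
Run the Ricci flow for a short time \cite{BMR} and rescale. This achieves the normalization of section~\ref{sec:smooth}, and changes the volume by a bounded factor.

Such a manifold has a triangulation by uniformly thick Riemannian simplices whose size is an absolute constant \cite{BDG}. The barycentric parametrizations of these simplices are uniformly bi-Lipschitz and have bounded second derivatives \cite{DGW}. Its standard subdivisions are therefore $C$-regular.

Suppose $\SW(X,\fs)\neq0$. Choose $\nabla$ so that $F_0$ is harmonic. Choose $\omega$ to be a harmonic form off the wall, with $\|\omega\|_2\leq2$. By \eqref{eq:basic} we may take $N=C(2+V)$. Let $\Lambda=N^{C_0}$, and choose a subdivision satisfying \eqref{eq:standing} with $\eta\geq N^{-C}$.

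In the radial gauge, the entries of $M_a$ and $H_a$, and the coefficients of the quadratic term, are integrals of explicit functions of the values of $\delta a$. In our present gauge they are multiplied by link variables. So they and their first derivatives on $B$ are bounded by $\eta^{-C}$. By Lemma~\ref{lemma:inv}, the same bound holds for $M_a^{-1}$. Since the spectrum of $\Gamma_a$ lies near $\pm1$, the Cauchy integral formula gives the same bound for its spectral projections and their first derivatives.

Hence each of the at most $Cn$ factors of the integrand in Theorem~\ref{thm:integral} has norm at most $\eta^{-C}$. The integrand is supported in $Y_0/U(1)$, which has dimension at most $Cn$ and volume at most $\eta^{-Cn}$. So
\[
|\SW(X,\fs)|\leq(Cn)^{Cn}\,\eta^{-Cn}\leq\exp(N^{C}). \qedhere
\]
\end{proof}

Manin and Weinberger \cite[Appendix]{MW} show that a smoothable PL manifold, with at most $L$ simplices at each vertex, has a smoothing of bounded geometry whose simplices have bounded volume. So Theorem~\ref{thm:C} has a purely combinatorial form.

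\begin{cor}
For each $L$ there is a constant $C_L$ with the following property. If a $4$-manifold with $b^+\geq2$ has a combinatorial triangulation with $m$ simplices, at most $L$ of which meet at any vertex, then its Seiberg--Witten invariants are at most $\exp(C_Lm^C)$ in absolute value.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The algorithm has the absolute constants of this paper built in. It has three stages. We refer to \cite{BCR} for the real algebraic geometry.

\emph{Stage 1: a smooth model.}
This stage is a search of the kind used in \cite{BHP}. A PL $4$-manifold has a smooth structure, which is unique up to diffeomorphism \cite{Ce}, \cite{HM}. By Nash's theorem, it is realized by a non-singular compact component of a real algebraic set, defined over the real algebraic numbers. This model has a smooth triangulation given by the nearest point projection of a polyhedron with rational vertices.

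Whether given data form such a model with such a triangulation is decidable, by Tarski's theorem. We run through all such data and all sequences of bistellar moves, until we find a triangulation equivalent to the input. The search stops by Pachner's theorem \cite{Pa}, and the moves carry along the orientation and the cohomology. From the semialgebraic data we compute bounds for the curvature and its derivatives, the injectivity radius, the volume, and the regularity of the triangulation. We then rescale the metric as in section~\ref{sec:smooth}.

\emph{Stage 2: spin$^c$ structures.}
Embed the spinor bundle in a trivial bundle $X\times\mathbb{C}^k$. A spin$^c$ structure is then a section of a Nash fiber bundle, whose compact fiber over $x$ consists of the $4$-dimensional subspaces of $\mathbb{C}^k$ with a Clifford action of $T_xX$. By polynomial approximation and nearest point projection, every spin$^c$ structure has a Nash model over the algebraic numbers. Such a model carries a Nash spin$^c$ connection, determined by the projected connection on $\det S^+$.

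We enumerate these models. Two of them differ by the line bundle of Clifford homomorphisms between them. The integral Chern class of this line bundle, and the class $c_1(\fs)$, can be computed by simplicial approximation. We use these classes to label the spin$^c$ structures.

The inequality \eqref{eq:basic} bounds the periods of $c_1(\fs)$ when $\SW(X,\fs)\neq0$. So it leaves a computable finite list of labels. We continue the enumeration until each label on the list has appeared.

\emph{Stage 3: the invariants.}
Harmonic self-dual forms are orthogonal to $\im d^+$. So $\Pi$ maps them into the orthogonal complement of $d^+WC^1$ in $T^+$, which has the same dimension $b^+$. By Theorem~\ref{thm:T}(2), it moves them by a relative amount $\lesssim\eta$. Thus the space of harmonic self-dual forms can be computed to any accuracy in $L^2$, and we can find by search a Nash form $\omega$ which is off the wall.

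For each spin$^c$ structure on the list, we compute $N$, put $\Lambda=N^{C_0}$, and subdivide until \eqref{eq:standing} holds. The integrand of Theorem~\ref{thm:integral} is built from solutions of ordinary differential equations with Nash coefficients, from integrals over simplices, and from spectral projections with a known gap. So it is a computable function, and its support lies in a known compact set. We evaluate the integral with error less than $1/2$, and round. This gives the Seiberg--Witten invariants.

Finally suppose that $b_1=0$, and take $\omega=0$. Then $B$ is convex, and we trivialize $E^-$ by parallel transport along rays. For a suitable $C$, Lemma~\ref{lemma:key} shows that the convex set
\[
\{\|W\delta a\|_p\leq\tfrac34\Lambda,\ \ |\xi|\leq\eta^{-C}\}
\]
contains all zeros of $\mu_K$, and that $|\mu_K|$ is at least a known power of $\eta$ on its boundary. We identify this boundary radially with the unit sphere. We then search for an equivariant polynomial map with rational coefficients which approximates $\mu_K$ there to within half of that lower bound. One exists, by the Stone--Weierstrass theorem and averaging over $U(1)$. By Theorem~\ref{thm:main}, it represents $\BF(X,\fs)$.
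\end{proof}

\section{Computation for Knot Surgeries}

We finish with the examples promised in Theorem~\ref{thm:C}. Let $X_k$ be obtained from an elliptic K3 surface by knot surgery along a fiber, using the connected sum of $k$ trefoils. By Fintushel and Stern \cite{FS}, $X_k$ is homeomorphic to K3, and its Seiberg--Witten invariants are the coefficients of the Alexander polynomial
\[
(t-1+t^{-1})^k .
\]
There are $2k+1$ coefficients. They alternate in sign, so setting $t=-1$ shows that their absolute values sum to $3^k$. Hence
\[
\max_{\fs}|\SW(X_k,\fs)|\geq\frac{3^k}{2k+1}.
\]

The exterior of the knot is assembled from $k$ trefoil exteriors and $k-1$ copies of the product of a circle with a pair of pants. The gluing maps match meridians with the circle factor, and longitudes with boundary curves of the pants. The manifold $X_k$ is the union of the complement of a fiber neighborhood in K3 with the product of this exterior and a circle.

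So $X_k$ is built from three kinds of pieces, with gluing maps which do not depend on $k$. Give each piece a fixed metric which is a product near the boundary and is compatible with these maps. After one rescaling, we obtain metrics on all the $X_k$ with sectional curvature in $[-1,1]$, injectivity radius at least $1$, and volume comparable to $k$. This completes the proof of Theorem~\ref{thm:C}.

We have not estimated the exponent in Theorem~\ref{thm:C}, or the running time in Theorem~\ref{thm:B}. In view of these examples, it would be interesting to know whether the upper bound can be improved to $\exp(CV)$.

\end{document}
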